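# Vortex filaments with corners, cusps and crossings in the Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the 3d Navier–Stokes equations when the initial vorticity is a divergence-free measure carried by finitely many $C^{1,\theta}$ arcs. The circulations and angles are arbitrary, and the arcs may cross, touch, overlap or branch. We first show that every conical configuration generates a smooth self-similar solution that approaches an Oseen vortex along each ray. We then glue such solutions to two-dimensional flows and obtain a smooth short-time solution for every configuration. This extends the theorem of Bedrossian, Germain and Harrop-Griffiths for smooth embedded curves. Finally, we show that a bound on the critical Morrey norm does not imply uniqueness among distributional solutions, even for the straight filament.

## 1. Introduction

### 1.1. Vortex filaments

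With unit viscosity, the vorticity of an incompressible fluid in $\mathbb R^3$ obeys
$$\partial_t\omega+u\cdot\nabla\omega-\omega\cdot\nabla u=\Delta\omega,\qquad u=(-\Delta)^{-1}\nabla\times\omega,\qquad \nabla\cdot\omega=0.\tag{NS}$$
For an oriented curve $\Gamma$, let $\delta_\Gamma$ be the unit tangent times arclength measure. The datum $\alpha\delta_\Gamma$ is a vortex filament of circulation $\alpha$. Bedrossian, Germain and Harrop-Griffiths [BGH] constructed short-time solutions for every $\alpha$ when $\Gamma$ is smooth, closed and embedded. Our aim is to treat singular geometries as well, such as polygons, crossing filaments, antiparallel filaments in contact, and branching filaments.

### 1.2. Criticality

The scaling $\omega\mapsto\lambda^2\omega(\lambda^2t,\lambda x)$ preserves both (NS) and the circulation, so a short time interval provides no smallness. The initial velocity is also not locally square integrable. A smooth embedded curve looks like a line when magnified. The line generates an explicit solution, the Oseen vortex, and [BGH] rests on its stability.

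This picture fails in two ways for singular curves. At a corner or a crossing, the magnified curve is a union of rays. No explicit solution is available there, and there is no reason to expect stability. Near a cusp or a tangential contact, two strands come arbitrarily close, so at every small time their viscous cores interact nonlinearly somewhere.

### 1.3. Earlier work

In 2d, every finite measure generates a unique solution, by Gallay and Wayne [GW] for one point vortex and by Gallagher and Gallay [GG] in general. In 3d, Giga and Miyakawa [GM] treated small data in a Morrey space, which covers all our geometries at small circulation.

For large circulation, besides [BGH], there are results for circles [FS, GS] and helices [GH] within their symmetry classes. Bedrossian and Golding [BG] gave further uniqueness criteria for the straight filament. They also pointed out that well-posedness may fail for rough or intersecting curves. The relation to the binormal flow is studied in [FV, FIV].

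Large self-similar solutions were first constructed by Jia and Šverák [JS1]. Extensions cover data in $L^{3,\infty}$, in $L^2_{\rm loc}$, and in critical Besov spaces with finite integrability exponent [BT, CW, AB]. The velocity of a conical filament lies in none of these spaces.

Non-uniqueness in other critical spaces has been shown by Coiculescu and Palasek [CP] and by Fujii [F]. The convex integration solutions of [BV, NW] have vorticity bounded in supercritical Lebesgue spaces.

### 1.4. A sketch of the results

**Theorem 1.1** (Simplified statement). *Let $\Gamma$ be any closed, piecewise $C^{1,\theta}$ curve and let $\alpha\in\mathbb R$. Then (NS) has a mild solution with datum $\alpha\delta_\Gamma$ that is smooth for $0<t\le T$ and satisfies*
$$|u(t,x)|\lesssim(\operatorname{dist}(x,\Gamma)+\sqrt t)^{-1}.$$

Corners of any angle, cusps, and infinitely many self-intersections are allowed. No spectral assumption is made. As in [BGH], the accompanying uniqueness statement is conditional. The next result shows that some condition is needed.

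**Theorem 1.2** (Simplified statement). *Each of these data, and the straight filament, has infinitely many distributional solutions whose vorticity stays bounded in the critical Morrey space.*

### Notation

We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and let $\mathbb P$ be the Leray projector. Convergence of measures is vague convergence. Throughout,
$$a=\tfrac78,\qquad\kappa=\tfrac1{16}.$$
For $P=(t,x)$, the rescaling of a velocity field is $f^P(s,y)=\sqrt t\,f(ts,x+\sqrt t\,y)$. The corresponding rescaling of a vorticity measure $\nu$ is denoted $\nu^P$.

## 2. Statement of results and outline of the proof

### 2.1. Function spaces

Let $\mathcal M$ be the Morrey space of vector measures with $\|\nu\|_{\mathcal M}=\sup_{x,r}r^{-1}|\nu|(B_r(x))<\infty$.

**Definition 2.1.** A *mild solution* is a bounded, weakly continuous, divergence-free map $\omega:[0,T]\to\mathcal M$ such that
$$\omega(t)=e^{t\Delta}\omega_0-\int_0^te^{(t-s)\Delta}\operatorname{div}(u\otimes\omega-\omega\otimes u)\,ds,\tag{2.1}$$
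with the integral converging absolutely in $\mathcal M$. For a *distributional mild solution*, we ask only that $u\otimes\omega$ be locally integrable at almost every time and that the integral converge in $\mathscr S'$.

We work mostly with the velocity equation
$$u=\mathcal H\omega_0-\mathcal B(u,u),\tag{2.2}$$
where
$$\mathcal H\nu=e^{t\Delta}(-\Delta)^{-1}\nabla\times\nu,\qquad \mathcal B(f,g)=\frac12\int_0^tK(t-s)*(f\otimes g+g\otimes f)\,ds,$$
and $K$ is the kernel of $e^{t\Delta}\mathbb P\operatorname{div}$. The kernels of $\mathcal H$ and $e^{t\Delta}\mathbb P$, and $K$ itself, are $O((|x|+\sqrt t)^{-j})$ with $j=2,3,4$ respectively. Each spatial derivative raises $j$ by one. In particular, on bounded subsets of $\mathcal M$, convergence of $\nu$ implies pointwise convergence of $\mathcal H\nu$. We use the standard fact that solutions of (2.2) are smooth on time intervals where they are bounded.

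For a weight $m>0$, let $X_T(m)$, or $X(m)$, be the space of Borel vector fields on $(0,T]\times\mathbb R^3$ with finite norm
$$\|f\|_m=\sup\sqrt t\,|f|/m.$$
For a closed set $\Sigma$, put $D_\Sigma=1+\operatorname{dist}(x,\Sigma)/\sqrt t$. We call $\Sigma$ *thin* if its $\rho$-neighborhood meets every ball of radius $r$ in volume $O(\rho^2r)$. Finite unions of points, rays and $C^1$ arcs are thin.

A weight is *tame* if
$$m(s,y)\le m(t,x)\,(t/s)^\kappa\,(1+|x-y|/\sqrt t)^a\qquad(s\le t).\tag{2.3}$$
Given a finite set $S$, write $\sigma=D_S$ and $\sigma_p=D_{\{p\}}$. A weight is *$S$-admissible* if (2.3) holds with $1+|x-y|/\sqrt t$ replaced by the smaller quantity
$$\max\{\sigma(t,x)/\sigma(t,y),\ \sigma(t,y)/\sigma(t,x)\}.$$
Examples are $\sigma^{-a}$, the weights $t^k\sigma^\beta$ with $k\ge0$ and $0\le\beta\le2\kappa$, and minima of admissible weights. If $S=\emptyset$, we set $\sigma=\infty$ and read these ratios as $1$. Our basic weighted estimate for $\mathcal B$ is Lemma A.1.

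### 2.2. The conical filament

**Theorem 2.2.** *Let $\nu=\sum_j\alpha_j\delta_{\ell_j}$, where the $\ell_j$ are finitely many rays oriented away from the origin and $\sum_j\alpha_j=0$. Then there is a self-similar mild solution with datum $\nu$, smooth for $t>0$, whose velocity $U$ solves (2.2) and satisfies*
$$|U-\mathcal H\nu|\lesssim t^{-1/2}(1+|x|/\sqrt t)^{-a}.\tag{2.4}$$

The heat flow of a straight filament is the Oseen vortex. Thus (2.4) says that $U$ approaches an Oseen vortex along each ray.

As in [JS1], we use the Leray–Schauder degree. The new difficulty is that the profile does not decay along the rays, so the stretching term in the energy estimate is large on an unbounded set. Let $J$ be the $H^1$ norm of the correction to the heat flow. We show that the self-similar drift makes the correction small beyond radius $J^{2+}$, where linear stability takes over. A weighted energy estimate carries this information inward to radius $J^{2-}$. The remaining ball can only supply energy $J^{2-}$, and this bounds $J$.

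### 2.3. The general filament

Let $\Gamma_1,\dots,\Gamma_N$ be compact oriented arcs with arclength parametrizations $\gamma_j\in C^{1,\theta}$, where $0<\theta\le1$. Let $\Gamma=\bigcup\Gamma_j$ and
$$\nu=\sum_j\alpha_j\delta_{\Gamma_j},\qquad\nabla\cdot\nu=0.$$
A *vertex* is a point at which two branches have different tangent lines. Cusps and tangential contacts are therefore not vertices.

At a vertex $p$, let $\nu_p$ be the conical filament obtained by replacing each branch by its tangent ray, and let $\Sigma_p$ be the union of these rays. Choose any solution $U_p$ for $\nu_p$ as in Theorem 2.2, centered at $p$.

**Theorem 2.3.** *Let $\mu^b\in L^{3/2}\cap L^q$ be divergence-free, with $q>\frac32$. There are $T,\epsilon>0$ and a finite set $S$ of vertices with the following properties. The set $S$ may be required to contain any given finite set of vertices.*

*(i) (Existence) There is a mild solution on $[0,T]$ with datum $\nu+\mu^b$, smooth for $t>0$. If $v$ is the velocity of the solution with datum $\mu^b$ alone, then*
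$$|u-v|\lesssim(\operatorname{dist}(x,\Gamma)+\sqrt t)^{-1}.$$

*(ii) (Structure) For $p\in S$ we have $\sqrt t\,|u-U_p|\lesssim t^\epsilon\sigma_p^\kappa$. Suppose that $S$ contains all vertices, and that $P_k=(t_k,x_k)$ satisfies $t_k\to0$ and $\sigma(P_k)\to\infty$. Then, along a subsequence, $\nu^{P_k}$ converges to a system of parallel straight filaments, and $u^{P_k}$ converges pointwise on $(0,1]\times\mathbb R^3$ to the 2d flow they generate.*

*(iii) (Uniqueness) Let $\tilde u$ be the velocity of a mild solution with the same datum. Assume that $\sqrt t\,\|\tilde u-u\|_{L^\infty}$ is bounded and tends to $0$ as $t\to0$. Assume also that $\tilde u-u=O(t^k)$ on $\{\sigma\le L\}$ for all $k$ and $L$. Then $\tilde u=u$.*

*(iv) (Lipschitz dependence) On bounded subsets of $L^{3/2}\cap L^q$, the time $T$ is uniform and the constructed map $\mu^b\mapsto u\in X_T(1)$ is Lipschitz.*

Theorem 2.6 of [BGH] concerns one smooth embedded curve and $\mu^b\in W^{1,12/11}\subset L^{3/2}\cap L^{12/7}$. It describes the solution in weighted vorticity norms, whereas we use pointwise velocity bounds. When there are no vertices, the second assumption in (iii) is empty. This includes curves whose only singularities are cusps and tangential contacts.

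We build an approximate solution from the $U_p$ near the vertices and from 2d multi-vortex flows elsewhere. Away from the vertices, the linearized operator is inverted by a blow-up argument, in the spirit of the limit operator method [RRS]. This uses the observation from [BGH] that a fixed axial frequency becomes negligible as $t\to0$.

The solutions $U_p$ may be unstable or degenerate. We need only a right inverse at the vertices, and one exists in the weight $t^\epsilon$ for all but countably many $\epsilon$. Related localizations of self-similar solutions appear in [JS2, ABC]. Resolving junctions by expanding solutions has a precedent in the curvature flow of networks [INS].

### 2.4. The uniqueness class

**Theorem 2.4.** *There is an absolute constant $C_*$ with the following property. Let $\omega$ be the Oseen vortex or a solution from Theorem 2.2 or 2.3, and let $0<t_0<T$. Then there are infinitely many distributional mild solutions $\tilde\omega$ on $[0,T]$ that equal $\omega$ on $[0,t_0]$ and satisfy $\sup_t\|\tilde\omega-\omega\|_{\mathcal M}\le C_*$.*

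These solutions are irregular at some positive times, and we do not claim that their Duhamel integrals converge in $\mathcal M$, as required in [BG]. We leave open uniqueness among all solutions that are smooth for $t>0$. We also make no claim that $U_p$ is unique.

## 3. The linearized problem

### 3.1. Statement of the estimates

Fix $N$ and $\alpha_*$. Let $\mathcal P$ be the compact set of measures $\sum_{j\le N}\alpha_j\delta_{L_j}$, with parallel lines $L_j$ and $|\alpha_j|\le\alpha_*$. For $\nu\in\mathcal P$, let $\mathcal U\nu$ be the velocity of the corresponding 2d solution. We call $\mathcal U\nu$ a *planar flow*. Its properties are collected in Lemma B.1.

**Proposition 3.1.** *Let $u$ be a planar flow. If $|w|\lesssim t^{-1/2-\kappa}$ and $w+2\mathcal B(u,w)=0$ on $(0,1)\times\mathbb R^3$, then $w=0$.*

**Definition 3.2.** Let $\Sigma$ be thin and let $V_n$ be bounded in $X_{T_n}(D_\Sigma^{-1})$, where $T_n\le\infty$. Let $S_n$ be finite sets, let $R_n\to\infty$, and let $\chi_n$ be the indicator of $\{D_{S_n}>R_n\}$. The sequence is *asymptotically planar* if, for any points $P_n=(t_n,x_n)$ with $t_n\le T_n$ and $\chi_n(P_n)=1$, every subsequence of $V_n^{P_n}$ has a further subsequence converging pointwise on $(0,1]\times\mathbb R^3$ to a planar flow.

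**Proposition 3.3.** *For an asymptotically planar sequence there is $C_1$ such that, for all large $n$, all $T\le T_n$ and all $S_n$-admissible $m$, the operator*
$$A_n=I+2\chi_n\mathcal B(V_n,\cdot)$$
*is invertible on $X_T(m)$, with $\|A_n^{-1}\|\le C_1$.*

The inverses are causal because $T$ is arbitrary. They agree for different weights because the minimum of two admissible weights is admissible.

### 3.2. Proof of Proposition 3.1

Take the lines parallel to the $x_3$-axis.

*Step 1: $u$ is an Oseen vortex and $w$ is independent of $x_3$.* Let $D$ be the weight associated with the vortex axis, so that $|u|\lesssim t^{-1/2}D^{-1}$. Apply Lemma A.1 three times, with $(m,b)$ equal to $(t^{-\kappa},1)$, $(t^{-\kappa}D^{-a},1)$ and $(t^{-\kappa}D^{-a},\frac74)$. This gives
$$|w|\lesssim t^{-1/2-\kappa}D^{-21/8}.$$
By Remark A.2, $\sqrt t\,\nabla w$ obeys the same bound.

The component $w_3$ solves a 2d advection-diffusion equation, so its $L^1(\mathbb R^2)$ norm is nonincreasing. This norm is $O(t^{1/2-\kappa})$, so $w_3=0$.

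Let $\Omega(\tau,\xi)$ be the vorticity of $(w_1,w_2)$ in self-similar variables, with $\tau=\log t$. It has mean zero by the decay of $w$, and $\|\langle\xi\rangle^{3/2}\Omega(\tau)\|_{L^2}\lesssim e^{-\kappa\tau}$. By (B.1),
$$\|\langle\xi\rangle^{3/2}\Omega(\tau)\|_{L^2}\lesssim e^{-(\tau-\tau')/8}e^{-\kappa\tau'}\longrightarrow0\qquad(\tau'\to-\infty).$$
Since $w$ is divergence-free and decays, it vanishes.

*Step 2: the general case.* Convolution in $x_3$ preserves the equation. We may therefore assume that $w$ has bounded frequencies in $x_3$. If $w$ vanishes for small times, then $w=0$ by Gronwall's lemma. Otherwise there are $P_n=(t_n,x_n)$ with $t_n\to0$ and
$$t_n^{1/2+\kappa}|w(P_n)|\ge\tfrac12\sup_{t\le t_n}t^{1/2+\kappa}\|w(t)\|_{L^\infty}>0.$$
Normalize $w^{P_n}$ to obtain $w_n$ with $|w_n(1,0)|=1$ and $|w_n|\le2s^{-1/2-\kappa}$.

At most one line survives the magnification, so a subsequence of $u^{P_n}$ converges to an Oseen vortex, possibly zero. By Lemma A.1, a subsequence of $w_n$ converges locally uniformly on $(0,1]\times\mathbb R^3$ to a nonzero solution of the limiting equation. Bernstein's inequality gives $\partial_3w_n\to0$, which contradicts Step 1. ∎

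### 3.3. Proof of Proposition 3.3

We first prove $\|w\|_m\le C_1\|A_nw\|_m$. If this fails, then along a subsequence there are $m_n$ and $w_n$ with $\|w_n\|_{m_n}=1$ and $\|A_nw_n\|_{m_n}\to0$. Choose $P_n$ with $\sqrt{t_n}|w_n(P_n)|\ge\frac12m_n(P_n)$. For large $n$ this forces
$$\chi_n(P_n)=1,\qquad\sqrt{t_n}\,|\mathcal B(V_n,w_n)(P_n)|\ge\tfrac15m_n(P_n).\tag{3.1}$$

Rescale at $P_n$ and divide by $m_n(P_n)$. The rescaled weights are tame. Since $D_{S_n}(P_n)\to\infty$, their upper limit is at most $s^{-\kappa}$. Moreover,
$$D_{S_n}(t_ns,x_n+\sqrt{t_n}y)-1\ge s^{-1/2}(R_n-1-|y|),$$
so the rescaled cutoffs eventually equal $1$ on each compact subset of $\{0<s<1\}$.

By Lemma A.1, a subsequence of the rescaled $w_n$ converges locally uniformly in $\{0<s<1\}$ to a field satisfying the hypotheses of Proposition 3.1. The limit is therefore zero. The last assertion of Lemma A.1, applied at $(1,0)$, now contradicts (3.1).

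To solve $A_nw=f$, first replace $f$ by $\mathbf 1_{t>\delta}f$. Since $V_n$ is bounded for $t\ge\delta$, this is a weakly singular Volterra equation, and its Neumann series converges on finite time intervals. The bound just proved is uniform in $\delta$. Lemma A.1 lets us pass to the limit $\delta\to0$. ∎

## 4. Nonlinear estimates for the conical filament

We prove Theorem 2.2. We may assume that the rays are distinct. Let $\Sigma$ be their union, $d=\operatorname{dist}(\cdot,\Sigma)$, $S=\{0\}$, and $H=\lambda\mathcal H\nu$ with $\lambda\in[0,1]$. All constants are uniform in $\lambda$. We identify a self-similar field with its profile at $t=1$, a function of $\xi$.

Let $\mathcal E$ be the space of self-similar elements of $X_\infty(\sigma^{-a})$. We seek $w\in\mathcal E$, with profile $W$, such that
$$w+2\mathcal B(H,w)+\mathcal B(w,w)+\mathcal B(H,H)=0.\tag{4.1}$$

### 4.1. Preliminary estimates

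We have $|\nabla^kH|\lesssim(d+\sqrt t)^{-1-k}$. If $\sigma(P_n)\to\infty$, every limit of $\nu^{P_n}$ is zero or a straight filament. Let $\chi_R$ be the indicator of $\{|x|>R\sqrt t\}$. Proposition 3.3, applied to arbitrary sequences $\lambda_n$ and $R_n\to\infty$, gives $R_0$ such that
$$\|(I+2\chi_R\mathcal B(H,\cdot))^{-1}\|_{X_T(m)\to X_T(m)}\lesssim1\tag{4.2}$$
for all $R\ge R_0$, $T\le\infty$ and admissible $m$.

**Lemma 4.1.** *At $t=1$ we have $H\cdot\nabla H=\nabla\pi+f$, with $\pi$ bounded and $|f|\lesssim\langle\xi\rangle^{-1}e^{-d^2/C}$. Moreover, $\|\mathcal B(H,H)\|_{\sigma^{-1}}\lesssim1$.*

*Proof.* Write $H\cdot\nabla H=\frac12\nabla|H|^2+(\nabla\times H)\times H$, and note that $|\nabla\times H|\lesssim e^{-d^2/C}$. Let $H_j$ be the Oseen vortex of circulation $\lambda\alpha_j$ on the line containing $\ell_j$. In a narrow cone about $\ell_j$, the difference $H-H_j$ is $O(\langle\xi\rangle^{-1})$ and its curl is $O(e^{-|\xi|^2/C})$. By radial symmetry, $(\nabla\times H_j)\times H_j$ is the gradient of a function with Gaussian decay away from the line. Cutting these functions off to the cones gives the decomposition.

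Extend $f$ self-similarly. Then $\mathcal B(H,H)=\int_0^te^{(t-s)\Delta}\mathbb Pf\,ds$, and
$$|f(s,y)|\lesssim s^{-3/4}(|y|+\sqrt s)^{-1}(d(y)+\sqrt s)^{-1/2}.$$
For $r\ge\sqrt{1-s}$, Hölder's inequality and (A.1) bound the average of $|f(s)|$ over $B_r(\xi)$ by $Cs^{-3/4}\langle\xi\rangle^{-1}(1+r)^{-1/2}$. Summing over dyadic $r$ gives
$$|\mathcal B(H,H)(1,\xi)|\lesssim\langle\xi\rangle^{-1}\int_0^1s^{-3/4}(1+|\log(1-s)|)\,ds.\qquad∎$$

The next lemma measures the gain due to the self-similar drift.

**Lemma 4.2.** *For $2<p<\infty$ and $G\in H^1(\mathbb R^3)$,*
$$\int_0^1\!\!\int\frac{|G(y/\sqrt s)|}{(|\xi-y|+\sqrt{1-s})^4}\,dy\,\frac{ds}s\lesssim_p|\xi|^{-1/p}\|G\|_{H^1}.$$

*Proof.* Take $\xi=\rho e_1$ and define $r$ by $\frac1p+\frac2r=\frac12$. Let $h(y_1)=\|G(y_1,\cdot)\|_{L^r(\mathbb R^2)}$. The embeddings
$$H^1\subset H^{1/2-1/p}(\mathbb R;H^{1-2/r}(\mathbb R^2))\subset L^p(\mathbb R;L^r)$$
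give $\|h\|_{L^p}\lesssim\|G\|_{H^1}$. Let $h^*$ be the maximal function of $h$. Hölder's inequality in $(y_2,y_3)$, followed by integration in $y_1$, bounds the left side by a multiple of
$$\int_0^1s^{1/r}(1-s)^{-1/2-1/r}\,h^*(\rho/\sqrt s)\,\frac{ds}s.$$
Apply Hölder's inequality with respect to $ds/s$. We have $(\frac12+\frac1r)p'<1$ and $\int_0^1h^*(\rho/\sqrt s)^p\frac{ds}s\le\frac2\rho\|h^*\|_{L^p}^p$, which proves the lemma. ∎

### 4.2. The a priori bound

**Proposition 4.3.** *The solutions $w\in\mathcal E$ of (4.1) are bounded in $\mathcal E$, uniformly in $\lambda$.*

*Proof.* Put $G=H\otimes W+W\otimes H+W\otimes W$. Since $a>\frac34$, both $G$ and $f$ lie in $L^2$. Their self-similar extensions have $L^2$ norms proportional to $t^{-1/4}$ and $t^{-3/4}$. The energy estimate for the heat equation therefore gives $W\in H^1$.

Let $J=\max(\|W\|_{H^1},J_0)$, where $J_0$ is a large constant. With $\mathcal L=-\Delta-\frac12\xi\cdot\nabla-\frac12$, the smooth profile $W$ solves
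$$\mathcal LW+(H+W)\cdot\nabla W+W\cdot\nabla H+\nabla\Pi=-\mathbb Pf,\qquad\|\Pi\|_{L^2}\lesssim J^2.\tag{4.3}$$
The integrations by parts below are justified by inserting a cutoff $\zeta(\xi/L)$ and letting $L\to\infty$. Set
$$k=1+4\|\nabla\mathcal H\nu(1)\|_{L^\infty},\qquad\varepsilon=\frac1{6k},\qquad R=J^{2+2\varepsilon}.$$

*Step 1: the interior.* We claim that, for all $\rho\ge1$,
$$\|W\|_{H^1}^2\lesssim\rho+\int_{|\xi|>\rho}|W|^2.\tag{4.4}$$
We modify the background by a version of Hopf's device; compare [BT]. Fix $t_1>1$ with $\|\nabla H(t_1)\|_{L^\infty}\le\frac18$, and let $Y=\lambda\int_1^{t_1}e^{s\Delta}\nu\,ds$. Then $\nabla\times Y=H(1)-H(t_1)$. By homogeneity, $\xi\cdot\nabla e^{s\Delta}\nu=-(2+2s\Delta)e^{s\Delta}\nu$. Hence $Y$, $\xi\cdot\nabla Y$ and their derivatives are $O(e^{-d^2/C})$.

Let $Z=\nabla\times(\zeta(\xi/\rho)Y)$, where $\zeta\in C_c^\infty$ equals $1$ on $B_1$. Then
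$$\|Z\|_{H^2}+\|\xi\cdot\nabla Z\|_{L^2}\lesssim\sqrt\rho,\qquad\|Z\|_{W^{1,\infty}}\lesssim1.$$
The pair $\tilde W=W+Z$, $\tilde H=H-Z$ solves (4.3) with a right side of $L^2$ norm $O(\sqrt\rho)$. Also $|\nabla\tilde H|\le\frac18$ on $B_\rho$. Testing with $\tilde W$ gives
$$\|\nabla\tilde W\|_{L^2}^2+\tfrac14\|\tilde W\|_{L^2}^2\le\tfrac18\|\tilde W\|_{L^2}^2+C\int_{|\xi|>\rho}|\tilde W|^2+C\sqrt\rho\,\|\tilde W\|_{L^2},$$
and (4.4) follows.

*Step 2: smallness far out.* Let $\Lambda(\rho)=\sup_{|\xi|\ge\rho}|W|$. Since $\|K(t)\|_{L^{4/3}}\lesssim t^{-7/8}$, equation (4.1) gives
$$\Lambda(0)\lesssim1+\|G\|_{L^4}\lesssim J+\Lambda(0)^{1/2}J^{3/2}.$$
Thus $\Lambda(0)\lesssim J^3$.

Now let $\rho\ge J^2$, and use $|G|\lesssim(1+\Lambda(\rho))|W|+\mathbf 1_{B_\rho}|W|^2$ in (4.1). For $|\xi|\ge2\rho$, the last term contributes $O(\rho^{-4}J^2)$. Lemmas 4.1 and 4.2, with $p=2+\varepsilon$, give
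$$\Lambda(2\rho)\lesssim\rho^{-1/p}J\,(1+\Lambda(\rho)).$$
We have $R^{-1/p}J=J^{-\varepsilon/p}$. For $J_0$ large, a number of iterations depending only on $\varepsilon$ therefore yields
$$\Lambda(R/2)\lesssim J^{-\varepsilon/p}.\tag{4.5}$$

*Step 3: decay far out.* Put $w_1=\chi_Rw$ and $w_0=w-w_1$. These have disjoint supports, so
$$w_1+2\chi_R\mathcal B(H,w_1)=-\chi_R\big[\mathcal B(w_1,w_1)+\mathcal B(2H+w_0,w_0)+\mathcal B(H,H)\big].$$
We estimate the middle term at $(1,\xi)$ with $|\xi|>R$. Its integrand is supported in $|y|\le R\sqrt s$.

Where $s\le\frac12$ or $|y|\le\frac12R\sqrt s$, the kernel is $O(|\xi|^{-4})$. This part contributes $O(|\xi|^{-4}(R^3+J^2))$. Elsewhere, $H$ and $w_0$ are bounded by (4.5), and $|\xi-y|\ge\frac12|\xi|(1-s)$. This part contributes at most a multiple of
$$\int_{1/2}^1\frac{ds}{|\xi|(1-s)+\sqrt{1-s}}\lesssim\frac{\log|\xi|}{|\xi|}.$$

Lemma A.1 gives $\|\mathcal B(w_1,w_1)\|_{\sigma^{-a}}\lesssim\Lambda(R)\|w_1\|_{\sigma^{-a}}$. We apply (4.2) and absorb this term using (4.5). The result is
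$$|W(\xi)|\lesssim\langle\xi\rangle^{-a}\qquad(|\xi|>R),\tag{4.6}$$
with a constant independent of $J$. In particular, $\int_{|\xi|>R}|\nabla H||W|^2\lesssim1$.

*Step 4: conclusion.* Test (4.3) with $\phi W$, where $\phi=\min(1,|\xi|/R)^k$. The terms containing $\nabla\phi$, other than the drift term, are $O(J^3/R)$. Hence
$$\tfrac14\int(\phi+\xi\cdot\nabla\phi)|W|^2\le\int\phi|\nabla H||W|^2+CJ^3/R+CJ.$$
On $B_R$ we have $\xi\cdot\nabla\phi=k\phi$, which absorbs the stretching term there. Outside $B_R$ we use Step 3. This gives $\int\phi|W|^2\lesssim J$.

Finally, take $\rho=J^{2-\varepsilon}$ in (4.4):
$$\|W\|_{H^1}^2\lesssim J^{2-\varepsilon}+(R/\rho)^kJ=J^{2-\varepsilon}+J^{3/2}.$$
So $J$ is bounded, and with it $R$ and $\Lambda(0)$. The proposition now follows from (4.6). ∎

### 4.3. Proof of Theorem 2.2

With $\chi=\chi_{R_0}$, equation (4.1) is equivalent to
$$w=-(I+2\chi\mathcal B(H,\cdot))^{-1}\big[2(1-\chi)\mathcal B(H,w)+\mathcal B(w,w)+\mathcal B(H,H)\big].$$
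The inverse commutes with scaling, so it preserves $\mathcal E$. It is also norm-continuous in $\lambda$. By Lemma A.1, the profiles of $\mathcal B(H,w)$ and $\mathcal B(w,w)$ are locally equicontinuous for bounded $w$, and the latter is $O(\langle\xi\rangle^{-2a})$. The right side is therefore a continuous compact map $[0,1]\times\mathcal E\to\mathcal E$.

By Proposition 4.3, the Leray–Schauder degree on a large ball is independent of $\lambda$. At $\lambda=0$, deform further through $w=-\tau\mathcal B(w,w)$ with $\tau\in[0,1]$. Any solution satisfies $\|\nabla W\|_{L^2}^2+\frac14\|W\|_{L^2}^2=0$, so the degree is $1$.

Hence there is a solution for $\lambda=1$, and we set $U=H+w$. Section 6.3, with $v=0$, shows that its vorticity is a mild solution. ∎

## 5. The general filament

### 5.1. Geometry

We may assume that $q<3$ and $\theta\le1-\frac3{2q}$. Subdivide the arcs so that the tangent oscillates by at most $\frac12$ on each. Put
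$$c=\theta/16,\qquad D=D_\Gamma,\qquad\alpha_*=\textstyle\sum|\alpha_j|,\qquad w_p=U_p-\mathcal H\nu_p.$$
If $\gamma_i(s)=\gamma_j(s')$ and the tangent lines differ, then
$$|\gamma_i(\tau)-\gamma_j(\tau')|\gtrsim|\tau-s|+|\tau'-s'|\tag{5.1}$$
near $(s,s')$. So there are at most countably many vertices. Exhaust them by increasing finite sets $S_n$.

Choose $R_n\ge n$ so large that the following hold.

- (a) For $p\in S_n$, distinct rays of $\Sigma_p$ are at distance at least $n$ from each other outside $B_{R_n/2}(p)$.
- (b) $R_n^{-3/8}\sum_{p\in S_n}\|w_p\|_{\sigma_p^{-a}}\le1/n$.
- (c) For $p\in S_n$ and $\chi_p=\mathbf 1_{\{\sigma_p>R_n\}}$, the operator $A_p=I+2\chi_p\mathcal B(U_p,\cdot)$ is invertible on $X_T(m)$, uniformly in $T\le\infty$ and in $\{p\}$-admissible $m$.

Condition (c) can be met by (4.2), since $\chi_p\mathcal B(w_p,\cdot)$ has norm $O(R_n^{-a})$.

Next choose $T_n\le1/n$ so that, for $t\le T_n$ and $p\in S_n$:

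- (d) The set $\Gamma\cap B_{t^{1/2-2c}}(p)$ lies within distance $\sqrt t/n$ of $\Sigma_p$.

This is possible because $(\frac12-2c)(1+\theta)>\frac12$.

### 5.2. The approximate solution

Take a closed ball of $\mathcal M$ containing $\mathcal P$ and all the $\nu^P$. It is compact and metrizable for vague convergence. By Lemma B.1 and Tietze's theorem, there is a continuous function $\Psi$ on this ball such that
$$\Psi(\nu')=(\mathcal U\nu'-\mathcal H\nu')(1,0)\qquad(\nu'\in\mathcal P).$$
Let $C_0$ be the constant in Lemma B.1. Set $\Theta(P)=t^{-1/2}\Psi(\nu^P)$ if $|\Psi(\nu^P)|\le2C_0/D(P)$, and $\Theta(P)=0$ otherwise. This field accounts for the interaction of nearby strands. Define
$$V_n^\flat=\mathcal H\nu+\mathbf 1_{\{D_{S_n}>t^{-c}\}}\Theta,\qquad V_n=V_n^\flat+\sum_{p\in S_n}w_p.$$
These fields need not be continuous or divergence-free, which is harmless in (2.2). The $V_n^\flat$ are uniformly bounded in $X(D^{-1})$.

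**Lemma 5.1.** *The sequence $V_n^\flat$ is asymptotically planar. More precisely, for $P_n$ as in Definition 3.2, after extraction we have $\nu^{P_n}\to\nu'\in\mathcal P$ and $(V_n^\flat)^{P_n}\to\mathcal U\nu'$.*

*Proof.* After extraction, each rescaled arc either escapes to infinity or converges to a line or a half-line. Suppose that two limits are not parallel. The two arcs then have points within $O(\sqrt{t_n})$ of $x_n$, and these points accumulate at a vertex $p$. By (5.1), $|x_n-p|\lesssim\sqrt{t_n}$. This is impossible, because $p\in S_n$ for large $n$ and $R_n\to\infty$. So all limits are parallel. Since $\nu'$ is divergence-free, it consists of full lines, and $\nu'\in\mathcal P$.

Fix $Q=(s,y)$ and let $Q_n=(t_ns,x_n+\sqrt{t_n}y)$. Then
$$\Psi(\nu^{Q_n})\to\sqrt s\,(\mathcal U\nu'-\mathcal H\nu')(Q),\qquad\limsup D(Q_n)\le D_{\operatorname{supp}\nu'}(Q).$$
By Lemma B.1, the truncation in $\Theta$ does not affect the limit. Thus $\Theta^{P_n}(Q)\to(\mathcal U\nu'-\mathcal H\nu')(Q)$.

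It remains to consider the indicator. If it vanishes at $Q_n$ for infinitely many $n$, then $R_n<D_{S_n}(P_n)\lesssim t_n^{-c}$ for those $n$. By (a) and (d), $\nu'$ is then carried by a single line. In that case $\mathcal U\nu'=\mathcal H\nu'$, and the indicator does not affect the limit either. ∎

Let $E_n^\flat=V_n^\flat-\mathcal H\nu+\mathcal B(V_n^\flat,V_n^\flat)$. By Lemmas 5.1, A.1 and B.1, the supremum of $\sqrt t\,|E_n^\flat|$ over $\{t\le T_n,\ \chi_n=1\}$ tends to zero. Also, $E_n^\flat$ is uniformly bounded in $X(D^{-1})$. Interpolating gives
$$\eta_n:=\|\chi_nE_n^\flat\|_{X_{T_n}(D^{-1/2})}\to0.\tag{5.2}$$

### 5.3. The error

We now drop the index $n$ from $S$, $V$ and $\chi$. Constants $C$ are independent of $n$, constants $C_n$ may depend on it, and $T\le T_n$ is small depending on $n$. For $0<\epsilon<c\kappa^2$, put
$$m=\min(1,t^\epsilon\sigma^\kappa),\qquad m'=t^\epsilon\sigma^{2\kappa},\qquad\mathbf X=X_T(mD^{-1/2}).$$
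If $S=\emptyset$, then $m=1$ and all terms involving $m'$ are omitted.

**Lemma 5.2.** *The fields $r_p=V-U_p$ and $E=V-\mathcal H\nu+\mathcal B(V,V)$ satisfy*
$$\sqrt t\,|r_p|\le C_n(t^c\sigma_p)^\kappa D_{\Gamma\cup\Sigma_p}^{-a},\tag{5.3}$$
$$\limsup_{T\to0}\|E\|_{\mathbf X}\le\eta_n,\qquad\lim_{T\to0}\|E\|_{m'}=0.\tag{5.4}$$

*Proof.* We have $r_p=\mathcal H(\nu-\nu_p)+r_p'$, where
$$r_p'=\mathbf 1_{\{\sigma>t^{-c}\}}\Theta+\sum_{p'\in S\setminus\{p\}}w_{p'}.$$
Both terms are bounded in $X(D_{\Gamma\cup\Sigma_p}^{-a})$. This proves (5.3) where $\sigma_p\ge t^{-c}$.

Where $\sigma_p<t^{-c}$, the $\Theta$ term vanishes and $\sqrt t\,|r_p'|\le C_nt^{a/2}$. Compare each branch at $p$ with its tangent ray up to arclength $\ell=t^{1/2-2c}$, and bound the remaining parts separately. This gives
$$|\mathcal H(\nu-\nu_p)|\le C_n(t^{-3/2}\ell^{2+\theta}+\ell^{-1})\le C_nt^{-1/2+2c}.$$
In this region $t^{2c}\le t^c\sigma_p^{-1}$. So (5.3) holds for both $r_p$ and $r_p'$.

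Since $w_p=-\mathcal B(U_p,U_p)$, we have $E=r_p'+\mathcal B(r_p,V+U_p)$. Apply Lemma A.1 and minimize over $p$ to get
$$\sqrt t\,|E|\le C_n(t^c\sigma)^\kappa.$$
This proves the second limit in (5.4). On $\{m<1\}$ we have $D\le\sigma<t^{-\epsilon/\kappa}$, so
$$\sqrt t\,|E|\le C_nt^{c\kappa-9\epsilon}\,mD^{-1/2}$$
there, and $c\kappa>9\epsilon$.

On $\{m=1\}$ we have $\sigma\ge T^{-\epsilon/\kappa}$, which exceeds $R_n$ for small $T$. Lemma A.1 gives $\sqrt t\,|E-E^\flat|\le C_n\sigma^{-a}\le C_n\sigma^{-3/8}D^{-1/2}$. Together with (5.2), this proves the first limit. ∎

## 6. Nonlinear estimates with vertices

### 6.1. A right inverse

**Proposition 6.1.** *For large $n$ there is $\epsilon\in(0,c\kappa^2)$ such that, for small $T$, the operator $I+2\mathcal B(V,\cdot)$ has a linear right inverse $\mathcal R$ on $\mathbf X$ with*
$$\|\mathcal Rf\|_{\mathbf X}\le C\|f\|_{\mathbf X}+C_n\|f\|_{m'}.$$

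*Proof. Step 1: away from the vertices.* Let $A=I+2\chi\mathcal B(V,\cdot)$, and let $\tilde m$ be any admissible weight. On the support of $\chi$ we have $\sigma_p^{-a}\le R_n^{-3/8}D^{-1/2}$. By Lemma A.1 and (b), the operator $\chi\sum_p\mathcal B(w_p,\cdot)$ maps $X(\tilde m)$ to $X(\tilde mD^{-1/2})$ with norm at most $C/n$.

Proposition 3.3 and Lemma 5.1 now give $\|A^{-1}\|\le C$ on $X(\tilde m)$. The identity $A^{-1}f=f-2\chi\mathcal B(V,A^{-1}f)$ gives the same bound on $X(\tilde mD^{-1/2})$. We have
$$(I+2\mathcal B(V,\cdot))A^{-1}=I+\mathcal K,\qquad\mathcal K=2(1-\chi)\mathcal B(V,A^{-1}\cdot).$$

*Step 2: the model at a vertex.* Consider $\mathcal K_p=2(1-\chi_p)\mathcal B(U_p,A_p^{-1}\cdot)$, acting on fields supported in $\{\sigma_p\le R_n\}$ with $t\in(0,\infty)$. It is causal, commutes with scaling, and is bounded on $X_\infty(1)$.

Let $h_j$ be the restriction of $h$ to $4^{j-1}<t\le4^j$, rescaled to the slab $j=0$. The norm $\|h\|_{t^\epsilon}$ is equivalent to $\sup_j4^{-\epsilon j}\|h_j\|_\infty$. For $h$ with finite norm,
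$$(\mathcal K_ph)_j=\sum_{i\ge0}K_ih_{j-i}.$$
The operators $K_i$ are uniformly bounded. They are compact by Lemma A.1 and the Arzelà–Ascoli theorem.

The operator $I+K_0$ is injective. Indeed, an element $h$ of its kernel gives $w=A_p^{-1}h$, which vanishes for $t\le\frac14$ and solves $w+2\mathcal B(U_p,w)=0$ for $t\le1$. Gronwall's lemma gives $w=0$ there, so $h=0$.

By the analytic Fredholm theorem, $I+\sum K_iz^i$ is invertible outside a discrete subset of the unit disc. Choose $\epsilon\in(0,c\kappa^2)$ so that the circle $|z|=4^{-\epsilon}$ avoids these sets for all $p\in S$. Near this circle, the inverse has a Laurent expansion $\sum_{i\in\mathbb Z}L_iz^i$ with $\sum\|L_i\|4^{-\epsilon i}<\infty$. Convolution with $(L_i)$ inverts $I+\mathcal K_p$ in the norm $\|\cdot\|_{t^\epsilon}$. Extending by zero and then restricting, we obtain a right inverse on $(0,T]$ whose norm is bounded independently of $T$.

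*Step 3: comparison.* Let $Y$ be the subspace of $X_T(t^\epsilon)$ of fields supported in $\{\sigma\le R_n\}$. For small $T$, each $h\in Y$ splits into disjointly supported pieces $h_p$, one for each $p\in S$. Let $w=A^{-1}h$, so that $\|w\|_{t^\epsilon}\le C\|h\|_Y$. Then
$$A_pw-h_p=(h-h_p)+2(\chi_p-\chi)\mathcal B(V,w)-2\chi_p\mathcal B(r_p,w).$$
The first two terms are supported where $\sigma_p\ge T^{-1/2}/C_n$. For the third, (5.3) gives
$$\|\mathcal B(r_p,w)\|_{t^\epsilon\sigma_p^\kappa}\le C_nT^{c\kappa}\|h\|_Y.$$
By (c), it follows that $\|w-A_p^{-1}h_p\|_{t^\epsilon\sigma_p^\kappa}\le C_nT^{c\kappa}\|h\|_Y$. Consequently,
$$\Big\|\mathcal Kh-\sum_p\mathcal K_ph_p\Big\|_Y\le C_nT^{c\kappa}\|h\|_Y.$$

For small $T$, a Neumann series gives a right inverse $\mathcal Q$ of $I+\mathcal K$ on $Y$, of norm at most $C_n$. Set $\mathcal Rf=A^{-1}(f-\mathcal Q\mathcal Kf)$. The stated bound follows from $\|\mathcal Kf\|_Y\le C_n\|f\|_{m'}$ and $\|h\|_{\mathbf X}\le C_n\|h\|_Y$. ∎

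### 6.2. The fixed point

The velocity of $\mu^b$ lies in $L^3\cap L^{3q/(3-q)}$. The classical $L^p$ theory (see [K]) gives a solution $v\in C([0,T];L^3)\cap X_T(t^\theta)$. Its existence time is uniform, and its dependence on $\mu^b$ is Lipschitz, on bounded sets.

The field $u=v+V+w$ solves (2.2) if
$$w=-\mathcal R\big[E+\mathcal B(w,w)+2\mathcal B(v,V+w)\big].\tag{6.1}$$
Lemma A.1 gives $\|\mathcal B(w,w')\|_{m^2D^{-1}}\le C\|w\|_{\mathbf X}\|w'\|_{\mathbf X}$. Since $m^2\le T^\epsilon m'$, we obtain
$$\|\mathcal R\mathcal B(w,w')\|_{\mathbf X}\le(C+C_nT^\epsilon)\|w\|_{\mathbf X}\|w'\|_{\mathbf X}.$$
In the same way, and using (5.4),
$$\|\mathcal R\mathcal B(v,w)\|_{\mathbf X}\le C_nT^\theta\|w\|_{\mathbf X},\qquad\|\mathcal R\mathcal B(v,V)\|_{\mathbf X}\le C_nT^{\theta-\epsilon},\qquad\limsup_{T\to0}\|\mathcal RE\|_{\mathbf X}\le C\eta_n.$$
Choose a small radius $r_0$ independent of $n$, then $n$ large, and then $T$ small. The right side of (6.1) is a contraction on the ball of radius $r_0$ in $\mathbf X$. Since $V$ and $\mathcal R$ do not depend on $\mu^b$, this also proves (iv).

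The first part of (ii) follows from $u-U_p=v+r_p+w$. Suppose now that $S$ contains all vertices. Then $V_n^\flat$ no longer changes with $n$. After extraction, Lemma 5.1 therefore applies to every sequence $P_k$ as in (ii). Also, (5.2) improves (5.4) to $\|E\|_{\mathbf X}\to0$ as the time interval shrinks. Apply $A^{-1}$, on $X_{T'}(D^{-1/2})$, to
$$Aw=(1-\chi)w-\chi\big[E+\mathcal B(w,w)+2\mathcal B(v,V+w)\big].$$
Absorbing the quadratic term shows that the norm of $w$ in this space tends to zero as $T'\to0$. The second part of (ii) follows from Lemma 5.1.

### 6.3. Mild solution

The field $z=u-v\in X(D^{-1/2})$ solves
$$z+2\mathcal B(v,z)=\mathcal H\nu-\mathcal B(z,z).$$
The right side lies in $X(D^{-1})$. The operator $\mathcal B(v,\cdot)$ is small on both $X(D^{-1/2})$ and $X(D^{-1})$. Hence $z\in X(D^{-1})$, which is the bound in (i).

Let $\|f\|_{(p)}^p=\sup_{x,r}r^{-1}\int_{B_r(x)}|f|^p$. These norms are translation invariant and obey Hölder's inequality, and $\|\cdot\|_{(1)}=\|\cdot\|_{\mathcal M}$. We have $\|v\|_{(2)}\lesssim\|v\|_{L^3}$. Thinness, interpolation with $L^\infty$, and Remark A.2 give
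$$\|u\|_{(p)}+\sqrt t\,\|\nabla u\|_{(p)}\lesssim t^{1/p-1/2}\qquad(p>2).$$
Taking $p=\frac83$ gives $\|u\otimes\omega\|_{(4/3)}\lesssim t^{-3/4}$. The curl of (2.2) is therefore (2.1), and it yields $\|\omega\|_{(4/3)}\lesssim t^{-1/4}$. Then
$$\|u\otimes\omega\|_{\mathcal M}\le\|u\|_{(4)}\|\omega\|_{(4/3)}\lesssim t^{-1/2}.$$
So the integral in (2.1) converges absolutely and boundedly in $\mathcal M$. It tends to zero in $\mathscr S'$ as $t\to0$. This completes (i).

### 6.4. Uniqueness

A velocity whose vorticity is in $\mathcal M$ has absolute average $O(1/r)$ on balls of radius $r$. Together with $|\tilde u|\lesssim t^{-1/2}$, this makes $\mathcal B(\tilde u,\tilde u)$ converge absolutely. The field $\tilde u$ solves (2.2), because the difference of the two sides is curl-free and divergence-free, and its averages over large balls tend to zero. Hence $z=\tilde u-u$ satisfies
$$Az+\chi\mathcal B(2w+g,z)=(1-\chi)z,\qquad g=2v+z.$$

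Given $\eta>0$, we have $|g|\le\eta t^{-1/2}$ on a short time interval. Combining this with the bound on averages gives
$$|K(t-s)|*|g(s)|\lesssim\sqrt\eta\,(t-s)^{-3/4}s^{-1/4}.$$
Thus $\mathcal B(2w+g,\cdot)$ has norm at most $Cr_0+O(\sqrt\eta)$ on $X(t^k)$, uniformly in $k\ge0$. It follows that $A+\chi\mathcal B(2w+g,\cdot)$ is invertible on all these spaces.

By assumption, $z\in X(1)$ and $(1-\chi)z\in X(t^k)$. Therefore $z\in X(t^k)$ for every $k$. Finally, $z=-\mathcal B(u+\tilde u,z)$ gives
$$\|z\|_{t^k}\lesssim\|z\|_{t^k}\int_0^1s^{k-1}(1-s)^{-1/2}\,ds.$$
For large $k$ this forces $z=0$ on the short interval. Gronwall's lemma extends this to $(0,T]$. The proof of Theorem 2.3 is complete. ∎

## 7. Non-uniqueness in the Morrey class

We prove Theorem 2.4 by convex integration. We use concentrated Mikado flows [DS, BV] and averaging in time, as in [CL, BCK]. The Morrey bound comes from giving every jet the same large Reynolds number $M$. Such a jet carries $M$ times more quadratic stress than viscous stress, so the errors decay geometrically.

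For $\ell\in2^{\mathbb Z}$, let $[F]_\ell$ be the supremum of $\ell^{-1}\int_Q|F|$ over dyadic cubes $Q$ of side $\ell$. Then $[F]_\ell\le\|F\|_{L^{3/2}}$ and $\|F\|_{\mathcal M}\approx\sup_\ell[F]_\ell$.

A *subsolution* is a pair $(z,R)$, vanishing for $t\le t_0$, such that
$$(\partial_t-\Delta)z+\mathbb P\operatorname{div}(\mathcal N(z)+R)=0,\qquad\mathcal N(z)=u\otimes z+z\otimes u+z\otimes z.$$
Here $z$ is divergence-free and lies in $C_tL^p$ for all $1<p<\infty$. The tensor $R$ is symmetric and piecewise continuous in time with values in $L^{3/2}$.

**Lemma 7.1.** *Let $(z,R)$ be a subsolution, let $M\ge1$ and $\eta>0$, and let $\lambda\ge1$ be a step function on $[t_0,T]$. For every small dyadic $\delta$ there are $r\in(0,\delta)$ and a subsolution*
$$(z+w+y,\ \nabla w+\nabla w^T+R'),$$
*with $w$ smooth and compactly supported, such that at every time*
$$\|w\|_{L^{3/2}}+\|y\|_{L^3}+\|\nabla y\|_{L^{3/2}}+\|R'\|_{L^{3/2}}\le\eta,\tag{7.1}$$
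$$[\nabla w]_\ell+\frac1M[|w|^2]_\ell\le\frac{C_2\lambda}M([R]_\ell+\eta)+C_2M\min\Big(\frac\delta\ell,1,\frac\ell r\Big).\tag{7.2}$$
*The constant $C_2\ge1$ is absolute. Moreover, $w$ vanishes outside a finite union of time intervals of total length at most $\int dt/\lambda$.*

*Proof. Step 1: jets.* Fix $\psi\in C_c^\infty(0,1)$ and a smooth $\Phi$ supported in the unit disc, with $\int\psi^2=\int(\partial_1\Phi)^2=1$. In coordinates $(x',x_3)$ in which a given unit vector $e$ is $e_3$, set
$$J=\nabla\times\big(M\psi(x_3/\delta)\Phi(x'/r)e_2\big),\qquad J^0=\frac Mr\psi(x_3/\delta)(\partial_1\Phi)(x'/r)\,e.$$
These are supported in a cylinder of length $\delta$ and radius $r$. They satisfy $|J|+r|\nabla J|\lesssim M/r$ and $|J-J^0|\lesssim M/\delta$. As $r\to0$ with $\delta$ fixed:

- $J\to0$ in $L^p$ for $p<2$.
- $J\otimes J-J^0\otimes J^0\to0$ in $L^{3/2}$.
- $\operatorname{div}(J^0\otimes J^0)$ stays bounded in $\mathcal M$, since only $\psi$ is differentiated.
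- $J^0\otimes J^0\to M^2\delta\,\varrho_e\,e\otimes e$, where $\varrho_e$ is a probability measure with smooth density on the axis.

*Step 2: discretization.* Approximate $R$ in $L^{3/2}$, within $\eta/4$ uniformly in time, by a tensor $\bar R$ that is constant on finitely many products of intervals and dyadic cubes and vanishes elsewhere. We may take $\lambda$ constant on these intervals, and we treat each interval separately.

On each dyadic cube $Q$ of side $\delta$, diagonalize
$$\bar R+|\bar R|I=\sum_{i=1}^3c_{Q,i}\,e_{Q,i}\otimes e_{Q,i},\qquad0\le c_{Q,i}\le2|\bar R|.$$
Define $R^\delta=\sum c_{Q,i}(\mathbf 1_Q*\varrho_{e_{Q,i}})\,e_{Q,i}\otimes e_{Q,i}$. It is bounded uniformly in $\delta$, and it equals $\bar R+|\bar R|I$ except within $O(\delta)$ of the faces of the original cubes. For small $\delta$, the two tensors therefore differ by at most $\eta/4$ in $L^{3/2}$.

*Step 3: scheduling.* Let $\vartheta_{Q,i}=\lambda c_{Q,i}\delta^2/M^2$, which is at most $1$ for small $\delta$. Order the pairs $(Q,i)$ so that those inside any dyadic cube are consecutive. Lay intervals of lengths $\vartheta_{Q,i}$ end to end in this order, and reduce modulo $1$. Each pair receives at most two subintervals of $[0,1]$.

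Let $g_{Q,i}$ be a rescaled copy of $\psi$ on each of these subintervals, so that $\int_0^1g_{Q,i}^2=\vartheta_{Q,i}$. For any $\tau$ and any dyadic cube $Q'$ of side at least $\delta$,
$$\#\{(Q,i):Q\subset Q',\ g_{Q,i}(\tau)\ne0\}\le1+\sum_{Q\subset Q',\,i}\vartheta_{Q,i}\le1+\frac{6\lambda}{M^2\delta}\int_{Q'}|\bar R|.\tag{7.3}$$

Divide the time interval into $n$ equal periods. During the first fraction $1/\lambda$ of each period, let $\tau$ run linearly through $[0,1]$, and set
$$w=\sum g_{Q,i}(\tau)J_{Q,i},\qquad F=\sum g_{Q,i}(\tau)^2J^0_{Q,i}\otimes J^0_{Q,i}.$$
Set $w=F=0$ for the rest of the period. The jet $J_{Q,i}$ has direction $e_{Q,i}$. In successive periods, its base point runs through a sequence equidistributed in $Q$. Move the base points by at most $\delta/n$ so that the axes are disjoint. Then take $r=r_n\to0$ so small that the jets are disjoint and $\|\partial_tw\|_{L^{3/2}}\le1/n$.

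Each active jet contributes $O(M\delta)$ to $\int(|\nabla w|+|w|^2/M)$. So (7.3) gives (7.2) for $\ell\ge\delta$. A smaller cube meets $O(1)$ jets, and the pointwise bounds give (7.2) in that case.

*Step 4: the corrector.* Let
$$f_n=\partial_tw+\operatorname{div}(F-R^\delta),\qquad y=-\int_{t_0}^te^{(t-s)\Delta}\mathbb Pf_n\,ds.$$
The $f_n$ have a common compact support and are bounded in $L^\infty_t\mathcal M$. By equidistribution, they tend to zero in space-time distributions. Interpolating between $L^1$ and $L^\infty$ gives
$$\|e^{t\Delta}\mathbb Pf_n\|_{L^p}\lesssim t^{1/p-1}\quad(1<p<\infty),\qquad\|\nabla e^{t\Delta}\mathbb Pf_n\|_{L^{3/2}}\lesssim t^{-5/6}.$$
These singularities are integrable, and away from $s=t$ the heat kernel is smooth and rapidly decaying. Hence $y\to0$ in $C_tL^p$ and $\nabla y\to0$ in $C_tL^{3/2}$.

The new pair is a subsolution with
$$R'=(R+|\bar R|I-R^\delta)+(F-w\otimes w)-\big(\mathcal N(z+w+y)-\mathcal N(z)-w\otimes w\big).$$
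The first bracket has $L^{3/2}$ norm at most $\eta/2$. The other two tend to zero as $n\to\infty$, by Step 1, the convergence of $y$, and Hölder's inequality. This proves (7.1). ∎

*Proof of Theorem 2.4.* Let $\phi\in C_c^\infty((t_0,T)\times\mathbb R^3)$ be divergence-free, and set
$$z_0=\Delta\phi,\qquad R_0=\nabla(z_0-\partial_t\phi)+\nabla(z_0-\partial_t\phi)^T-\mathcal N(z_0).$$
This is a subsolution. Take $\phi$ so small that $\nabla z_0$ and $R_0$ have $L^{3/2}$ norm at most $1$.

Apply Lemma 7.1 repeatedly with $M=8C_2$, $\eta_k\le8^{-k}$ and $\delta_k\le r_{k-1}/2$, starting from $r_0=1$. Let $I_k$ be the union of time intervals carrying $w_k$, with $I_0=[t_0,T]$. Take $\lambda_k=2$ on $I_{k-1}$ and $\lambda_k=2^k$ elsewhere. Then $|I_k|\le\frac12|I_{k-1}|+2^{-k}T$, so $\sum|I_k|<\infty$.

Let $b_k(\ell)$ be the supremum in time of the left side of (7.2) at step $k$, with $b_0=0$. We have $[R_{k-1}]_\ell\le2b_{k-1}\mathbf 1_{I_{k-1}}+8^{1-k}$. Therefore
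$$b_k(\ell)\le\tfrac12b_{k-1}(\ell)+2\cdot4^{-k}+C_2M\min(\delta_k/\ell,1,\ell/r_k).$$
The ranges $[r_k,\delta_k]$ are geometrically separated. Hence $\sum_kb_k(\ell)$ is bounded by an absolute constant, and $b_k(1)\lesssim k2^{-k}$.

It follows that $z_k\to z$ in $C_tL^2_{\rm uloc}$ and $R_k\to0$ in $L^\infty_tL^1_{\rm uloc}$. Moreover, $\sum_k|\nabla(z_k-z_{k-1})|$ is bounded in $\mathcal M$ by an absolute constant. By dominated convergence, $z$ is the Biot–Savart velocity of its curl. Also, $\tilde u=u+z$ solves (2.2).

By the Borel–Cantelli lemma, at almost every time only finitely many $w_k$ are nonzero. At such times $z\in L^3$ and $\nabla z\in L^{3/2}$, so $\tilde u\otimes\tilde\omega$ is locally integrable. Taking the curl of (2.2) gives (2.1) in $\mathscr S'$.

Finally, by decreasing the $\eta_k$ we can make $z-z_0$ arbitrarily small in $L^{3/2}+L^3$. Varying $\phi$ gives infinitely many solutions. ∎

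## Appendix A. Kernel estimates

**Lemma A.1.** *Let $\Sigma$ be thin, $m$ tame, and $\frac12\le b\le\frac74$. If $|f||g|\le t^{-1}mD_\Sigma^{-b}$, then*
$$|\mathcal B(f,g)|\le Ct^{-1/2}mD_\Sigma^{-b},$$
*where $C$ depends only on the thinness constant.*

*Suppose that $f_n,g_n$ satisfy this hypothesis on $(0,1]$, with uniformly thin $\Sigma_n$ and tame $m_n$ such that $m_n(1,0)$ is bounded. Then $\mathcal B(f_n,g_n)$ is equicontinuous on compact subsets of $(0,1]\times\mathbb R^3$. If also $f_n\otimes g_n\to f\otimes g$ in distributions, then $\mathcal B(f_n,g_n)\to\mathcal B(f,g)$ uniformly on these sets.*

*Proof.* Let $d=\operatorname{dist}(\cdot,\Sigma)$. Summing over dyadic values of $d$, thinness gives
$$r^{-3}\int_{B_r(x)}(d+\sqrt s)^{-b}\,dy\lesssim(d(x)+r+\sqrt s)^{-b}\qquad(0<b<2).\tag{A.1}$$
Decompose the convolution into regions of radius $r=2^j\sqrt{t-s}$ with $j\ge0$. On each region the kernel is $O(r^{-4})$, the last factor in (2.3) is $O(2^{ja})$, and $r+\sqrt s\ge\sqrt t$. Hence
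$$|\mathcal B(f,g)(t,x)|\lesssim\frac{m(t,x)}{(d(x)+\sqrt t)^b}\sum_{j\ge0}2^{-j(1-a)}\int_0^t(t-s)^{-1/2}s^{b/2-1}(t/s)^\kappa\,ds.$$
This is the first assertion.

The same computation shows that the regions $s<\tau t$, $s>(1-\tau)t$ and $|x-y|>\sqrt t/\tau$ contribute $o(1)$ as $\tau\to0$, uniformly in $n$. On the remaining region the kernel is smooth and $f_n\otimes g_n$ is bounded. This proves the other assertions. ∎

**Remark A.2.** We twice pass from a bound on a solution to the same bound on $\sqrt t$ times its gradient. Rescale to $t=1$, and apply the Duhamel formula on $[\frac12,1]$ to spatial difference quotients. The velocity is bounded there, as is the gradient of the Oseen vortex. For $\tau\le1$, both $\nabla e^{\tau\Delta}$ and convolution with $K(\tau)$ have norm $O(\tau^{-1/2})$. For $\|\cdot\|_{(p)}$ this follows from Minkowski's inequality. For the norm $\sup\langle d\rangle^{21/8}|\cdot|$ it follows from the preceding proof, since $\frac{21}8=a+\frac74$. The singular Gronwall lemma then gives the gradient bound.

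## Appendix B. Two-dimensional results

We use three known facts.

1. A finite measure $\mu$ on $\mathbb R^2$ generates a unique solution $\omega\in C((0,\infty);L^1\cap L^\infty)$ that is bounded in $L^1$ and converges weakly to $\mu$ as $t\to0$ [GG, Theorems 1.1 and 1.2].
2. This solution satisfies $|\omega(t,x)|\le\frac Ct\int e^{-|x-y|^2/(8t)}\,d|\mu|(y)$, where $C$ depends only on a bound for the total variation of $\mu$. This is due to Carlen and Loss; see [GG, Sections 2.1 and 3].
3. Linearize the vorticity equation at the Oseen vortex of any circulation $\alpha$, in the variables $\tau=\log t$, $\xi=x/\sqrt t$, $\Omega=t\omega$. Then mean-zero solutions satisfy
$$\|\langle\xi\rangle^{3/2}\Omega(\tau)\|_{L^2}\lesssim_\alpha e^{-(\tau-\tau')/8}\|\langle\xi\rangle^{3/2}\Omega(\tau')\|_{L^2}\qquad(\tau\ge\tau').\tag{B.1}$$
This is due to Gallay and Wayne [GW]; see also [BGH, Proposition B.1].

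**Lemma B.1.** *For $\nu\in\mathcal P$, the flow $\mathcal U\nu$ solves (2.2), and*
$$|\mathcal U\nu|+|\mathcal H\nu|\le C_0t^{-1/2}D_{\operatorname{supp}\nu}^{-1}$$
*with $C_0=C_0(N,\alpha_*)$. If $\nu$ is carried by one line, then $\mathcal U\nu=\mathcal H\nu$. If $\nu_n\to\nu$ in $\mathcal P$, then $\mathcal U\nu_n\to\mathcal U\nu$ locally uniformly in $\{t>0\}$.*

*Proof.* The bound follows from the Gaussian estimate and the Biot–Savart law. The two sides of (2.2) are divergence-free, have the same curl, and decay away from the lines, so they agree. The statement about one line is the formula for the Oseen vortex.

For continuity, pass to a subsequence along which the directions and circulations converge, and each line either converges or escapes to infinity. After rotations, the problem is two-dimensional. By parabolic regularity, a further subsequence of the solutions converges locally uniformly.

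The Gaussian bound shows that the escaping vortices contribute nothing to the limiting vorticity or velocity. It also shows that the limit belongs to the uniqueness class above. Since $\|u_n\omega_n\|_{L^1}\lesssim t^{-1/2}$ uniformly in $n$, the limit has initial datum $\nu$. Uniqueness identifies it with $\mathcal U\nu$. ∎
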